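\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\A}{\mathbf A}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathsf W}

\begin{document}

\title[Almost global existence without decay]{Almost global existence for quasilinear Klein--Gordon equations on the line without decay of the data}
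\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider translation invariant quasilinear Klein--Gordon equations on the real line which derive from a Lagrangian. We prove that, for every $M$, data of size $\eps$ in a sufficiently regular Sobolev space give solutions which exist up to time $\eps^{-M}$. We assume no weighted norm, no null condition, and no defocusing sign. To our knowledge, the best previous lifespan was of order $\eps^{-4}$. The proof iterates normal form reductions on energy functionals to arbitrarily high order. The nearly resonant terms that remain include the self-interaction of small solitons, and we control them by a maximum principle in the frequency variable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the lifespan of small solutions to quasilinear Klein--Gordon equations on the real line, for data which lie in a Sobolev space but have no prescribed decay. We show that, for equations deriving from a Lagrangian, the lifespan exceeds every negative power of the size $\eps$ of the data.

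Long time existence is well understood in two other settings. For localized data on the line, dispersion gives an exponentially long lifespan, and global existence under a null condition \cite{MTT,D2}. On the circle there is no dispersion, but the linear frequencies are non-resonant for almost every mass. For Hamiltonian equations, Birkhoff normal forms then give the lifespan $\eps^{-M}$ for every $M$. See \cite{Ba,BG} for semilinear equations and \cite{D3} for quasilinear ones.

For Sobolev data on the line, both arguments fail. Linear waves have no rate of decay, and resonances are present for every mass because the frequencies form a continuum. In dimension two and higher, Delort and Fang \cite{DF} still obtained almost global solutions for a class of semilinear equations. In dimension one, Delort \cite{D1} obtained the lifespan $\eps^{-4}|\log\eps|^{-6}$ for a semilinear class. The best bound we know for quasilinear equations is $\eps^{-4}$, due to Huang, Ifrim, and Tataru \cite{HIT}.

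Ifrim and Tataru have developed a general theory of one-dimensional flows with small non-localized data \cite{IT1,IT2,IT3}; see also \cite{IMT}. For cubic equations of Schr\"odinger type, they prove global existence in the defocusing case. Without that assumption they obtain the lifespan $\eps^{-8}$, which they expect to be optimal in general. The obstruction is the presence of small solitons, which do not disperse. This leaves open whether a Hamiltonian structure yields almost global existence on the line, as it does on the circle. We answer this question positively for Klein--Gordon equations.

\subsection{The equation}

Let $G$ be a smooth real function near $0\in\R^3$ with $G(y)=O(|y|^3)$, and set
\[
\LL=\tfrac12\big(u_t^2-u_x^2-u^2\big)+G(u,u_t,u_x).
\]
We study real solutions of the Euler--Lagrange equation
\begin{equation}\label{KG}
\dt\frac{\partial\LL}{\partial u_t}+\dx\frac{\partial\LL}{\partial u_x}=\frac{\partial\LL}{\partial u},
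\qquad (t,x)\in\R\times\R.
\end{equation}
For small solutions, it takes the form
\begin{equation}\label{KG2}
u_{tt}+(c_++c_-)u_{tx}+c_+c_-u_{xx}+u=f.
\end{equation}
Here $c_\pm$ and $f$ are smooth functions of $(u,u_t,u_x)$, $c_\pm(0)=\pm1$, and $f$ is at least quadratic. The energy density and its flux,
\[
e=u_t\frac{\partial\LL}{\partial u_t}-\LL,\qquad J=u_t\frac{\partial\LL}{\partial u_x},
\]
satisfy $\dt e+\dx J=0$. The conserved energy controls only one derivative of $u$, which is not enough to continue a solution. We write
\[
\|u(t)\|_r^2=\|\jb{\dx}^{r+1}u(t)\|_{L^2}^2+\|\jb{\dx}^r\dt u(t)\|_{L^2}^2 .
\]

\subsection{Almost global existence}

\begin{theorem}\label{THM}
For every integer $M\ge1$, there exist integers $3\le m<s$ and $\eps_0>0$ with the following property. If $\|u(0)\|_s\le\eps\le\eps_0$, then \eqref{KG} has a unique solution
\[
u\in C([-T,T];H^{s+1}(\R))\cap C^1([-T,T];H^s(\R)),\qquad T=\eps^{-M}.
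\]
Moreover, $\big|\,\|u(t)\|_m^2-\|u(0)\|_m^2\,\big|\le\eps^{9/4}$ for $|t|\le T$.
\end{theorem}

Part of our argument resembles the method of Oh, Sosoe, and Tzvetkov \cite{OST}, which builds on \cite{GKO}. They differentiate by parts in the equation satisfied by a Sobolev energy, set aside the nearly resonant terms, and repeat the operation on the rest indefinitely. The result is a modified energy whose derivative is controlled by a much weaker norm. We also iterate normal form reductions, with a number of steps that tends to infinity with $M$, to prove two estimates.
\begin{itemize}
\item[(i)] An energy estimate with smoothing: $\|u\|_s$ grows at most linearly while $\|u\|_m$ is small, where the gap $s-m$ is arbitrarily large.
\item[(ii)] Almost conservation of $\|u\|_m$.
\end{itemize}

By (i), frequencies above a small power of $1/\eps$ are negligible in (ii). For the others, repeated normal form reductions lead to a nearly resonant system for a complex unknown $z$. In \cite{OST}, the nearly resonant terms are handled by counting divisors, which has no analogue on the line. Here they are of two kinds. Some contain two pairs of waves with different velocities, and we call them transversal. In the others, all the frequencies are close together. The second kind includes the self-interaction of a soliton, which is not integrable in time.

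Terms of the second kind do not change $\int w|\widehat z|^2d\xi$ if $w$ is affine near their frequency. We therefore work with
\[
U(t,b)=\int(\xi-b)_+|\widehat z(t,\xi)|^2d\xi
\]
and try to place the corner $b$ where there is no soliton. Since solitons can form and move, $b$ must depend on time. We let it maximize $U(t,b)-\Lambda(b-p)^2$, where $\Lambda$ is small and $p$ is a parameter. As $\partial_b^2U=|\widehat z|^2$, the spectral density is $O(\Lambda)$ on every scale around a maximizer, and this excludes solitons. Moreover, the motion of the maximizer does not contribute to the derivative of the maximum.

To bound the transversal terms, we add an interaction Morawetz functional to $U$ as a small perturbation. The resulting errors are again transversal terms, with a larger $\Lambda$ but with a small factor in front. Finitely many iterations then reach the time $\eps^{-M}$.

\begin{remark}
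Normal forms for Klein--Gordon equations go back to Shatah \cite{Sh}, and their quasilinear use in energies is developed in \cite{HITW,D3}. The weight in Section~\ref{SEC:4} is related to Alinhac's ghost weight \cite{Al}. Interaction Morawetz functionals originate in \cite{CKSTT,PV}, and their combination with corrected densities is due to \cite{IT1}. Touching by parabolas is borrowed from the Aleksandrov--Bakelman--Pucci method \cite{CC,Sa}. The final recursion is in the spirit of Dodson's long time Strichartz estimates \cite{Do}. We are not aware of an earlier use of a maximum principle in frequency to avoid solitons.
\end{remark}

\begin{remark}
Consider the Euler--Poisson system for electrons,
\[
n_t+(nv)_x=0,\qquad v_t+vv_x+p(n)_x/n=-E,\qquad E_x=1-n,
\]
with a smooth pressure law such that $p'(1)=1$. In the Lagrangian coordinate $a=x-E$, the function $u=E$ solves $u_{tt}+u+\partial_a\,p((1+u_a)^{-1})=0$, which is of the form \eqref{KG}. Hence small Sobolev perturbations of the equilibrium form no shocks before time $\eps^{-M}$. See \cite{GHZ} for localized perturbations.
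\end{remark}

\begin{remark}
The regularity $s$ grows with $M$, and we do not prove global existence. Unlike on the circle, no value of the mass is excluded, since the mass can be normalized by scaling.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{SEC:2} fixes the notation. Section~\ref{SEC:3} states (i) and (ii) precisely and deduces Theorem~\ref{THM}. We prove (i) in Section~\ref{SEC:4} and (ii) in Sections~\ref{SEC:5} and~\ref{SEC:6}.

\section{Notations}\label{SEC:2}

We write $f(x)=\int\widehat f(\xi)e^{ix\xi}d\xi$, $D=-i\dx$, and $\omega(\xi)=\jb\xi=(1+\xi^2)^{1/2}$. The center of an interval $B$ is $c_B$, and $2B$, $3B$ denote its concentric dilates.

Given $M$, we set $K=2M+20$. We then choose, in this order, a small $\eta>0$, an integer $k_0\ge(3M+20)/\eta$, a large integer $m$, and a small $\eps$. We put
\[
s=m+k_0,\qquad \sigma=m+\tfrac12,\qquad \lambda=\eps^{-\eta},\qquad \delta=\eps^{M+10},\qquad\gamma=\eps^{1/4}.
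\]
Constants in $\les$, $\sim$, and $O(\cdot)$ may depend on everything except $\eps$ and the solution. We write $X\lea Y$ if $X\les\lambda^CY$, where the exponent $C$ depends \emph{only on $M$}. Finitely many such exponents occur, and we choose $\eta$ so that $\lambda^C\le\eps^{-1/100}$ for all of them. Note that $\log(1/\delta)\ll\lambda$.

\section{Proof of Theorem \ref{THM}: Almost global existence}\label{SEC:3}

We use the classical local theory \cite{HKM}. Let $r\ge3$ be an integer. Data in $H^{r+1}\times H^r$ with $\|u(0)\|_3$ small give a unique local solution, which depends continuously on the data. It can be continued, with the same regularity, as long as $\|u(t)\|_3$ stays below a fixed small constant.

In the next two propositions, $u$ is a solution on $[0,T]$ with data in $H^\infty$, and
\begin{equation}\label{hyp}
T\le\eps^{-M},\qquad\|u(0)\|_s\le\eps,\qquad\sup_{0\le t\le T}\|u(t)\|_m\le\eps.
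\end{equation}

\begin{proposition}\label{PROP:high}
Under \eqref{hyp}, we have $\|u(t)\|_s\les1+t$ on $[0,T]$.
\end{proposition}

\begin{proposition}\label{PROP:low}
Under \eqref{hyp}, we have $\big|\,\|u(t)\|_m^2-\|u(0)\|_m^2\,\big|\lea\eps^{5/2}$ on $[0,T]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM}]
Suppose first that the data are in $H^\infty$. Apply Proposition~\ref{PROP:low} with $(2\eps,M+1)$ in place of $(\eps,M)$. As long as $t\le\eps^{-M}$ and $\|u\|_m\le2\eps$ on $[0,t]$, the quantity $\|u\|_m^2$ changes by at most $\eps^{9/4}$. In particular, $\|u\|_m\le\frac32\eps$. A continuity argument and the continuation criterion give the result for $t\geq 0$. General data follow by mollification and continuous dependence. Finally, reversing time gives another equation of the form \eqref{KG}.
\end{proof}

\section{Proof of Proposition \ref{PROP:high}: Normal form reductions on the energy}\label{SEC:4}

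\subsection{Repeated differentiation by parts}

We call $u_j=\dx^ju$ and $v_j=\dx^j\dt u$ \emph{jets}. We give $u_{j+1}$ and $v_j$ the order $j$, and $u$ the order $0$. Let $W_j$ be the Euclidean norm of the vector of jets of order at most $j$. Then $\|W_j\|_{L^2}\sim\|u\|_j$ and $\|W_{m-1}\|_{L^\infty}\les\eps$.

A \emph{coefficient} is a smooth function of the jets of order at most $n$ which vanishes at the origin. We start with $n=k_0$ and increase $n$ finitely many times. Its final value depends only on $k_0$, and $m$ is chosen much larger. By \eqref{KG2}, derivatives of coefficients in $t$ and $x$ are coefficients.

Set $r_j^\pm=v_j+c_\mp u_{j+1}$. For $m\le j\le s$, differentiating \eqref{KG2} gives
\begin{equation}\label{riem}
(\dt+c_\pm\dx)r_j^\pm=-u_j+\sum g\,y+O(W_m),
\end{equation}
where the sum is finite, the $g$ are coefficients, and the $y$ are jets of order at most $j$. Indeed, each nonlinear term is a smooth function of $(u,u_t,u_x)$ times jets of order at most $j$, whose orders add up to at most $j+1$. If one order exceeds $m$, the others are at most $k_0$. Otherwise all factors but one are bounded, and the term is $O(W_m)$.

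Let $\CC_l$ be the set of finite sums of terms $g\,y\,y'$. Here $g$ is a coefficient, and $y,y'$ are jets of order at most $s$ whose orders add up to at most $l$. We write $F\equiv F'$ if
\[
F-F'=\dt A+\dx B+O(W_n^2W_s^2+W_sW_m)\qquad\text{with }A,B\in\CC_{2s}.
\]

\begin{lemma}\label{LEM:dbp}
Every $F\in\CC_{2s}$ satisfies $F\equiv0$.
\end{lemma}

\begin{proof}
Elements of $\CC_{2m}$ are $O(W_sW_m)$. It thus suffices to show, for $2m<l\le2s$, that each element of $\CC_l$ is equivalent to one of $\CC_{l-1}$. We may assume that both jets have order greater than $m$, and we express them through the $r_j^\pm$. Note that $\dx r_j^\pm=r_{j+1}^\pm+(\dx c_\mp)u_{j+1}$.

For $g\,r_j^+r_{j'}^-$, take $A=(c_--c_+)^{-1}g\,r_{j-1}^+r_{j'}^-$. By \eqref{riem}, $\dt A+\dx(c_-A)$ equals the given term modulo $\CC_{l-1}$ and $O(W_sW_m)$.

For $g\,r_j^\pm r_{j'}^\pm$, we move derivatives from one factor to the other until $|j-j'|\le1$. If $|j-j'|=1$, the term is an $x$-derivative modulo $\CC_{l-1}$.

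It remains to treat $g\,(r_j^\pm)^2$. For $i\le n+1$, we have
\[
u_i=-(\dt\pm\dx)(v_i\mp u_{i+1})+O(W_{n+2}^2),\qquad v_i=(\dt\pm\dx)u_i\mp u_{i+1}.
\]
Apply these identities to the linear part of $g$. After increasing $n$, we obtain a linear coefficient $h$ with $(\dt+c_\pm\dx)h=g+O(W_n^2)$. Take $A=h\,(r_j^\pm)^2$. By \eqref{riem},
\[
\dt A+\dx(c_\pm A)=g\,(r_j^\pm)^2-2h\,r_j^\pm u_j+O(W_n^2W_s^2+W_sW_m),
\]
and $h\,r_j^\pm u_j\in\CC_{l-1}$.
\end{proof}

Since $(\dt+c_\mp\dx)u_s=r_s^\pm$, it follows from \eqref{riem} that
\[
\dt\big((r_s^\pm)^2+u_s^2\big)+\dx\big(c_\pm(r_s^\pm)^2+c_\mp u_s^2\big)\in\CC_{2s}+O(W_sW_m).
\]
Lemma~\ref{LEM:dbp} therefore provides corrected densities and fluxes
\[
\rho^\pm=\tfrac12\big((r_s^\pm)^2+u_s^2\big)+O(\eps W_s^2),\qquad
J^\pm=\pm\tfrac12\big((r_s^\pm)^2-u_s^2\big)+O(\eps W_s^2)
\]
such that
\begin{equation}\label{dens}
\dt\rho^\pm+\dx J^\pm=O(W_n^2W_s^2+W_sW_m).
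\end{equation}

\subsection{The quartic terms}

Let $\chi\ge0$ satisfy $\chi(x)\sim\chi(x')$ for $|x-x'|\le1$. The usual interpolation inequality on intervals of length $1/L$ gives
\begin{equation}\label{interp}
\int\chi|\dx^jf|^2\les L^{2j}\int\chi|f|^2+L^{2j-2l}\int\chi|\dx^lf|^2,\qquad L\ge1,\ 0\le j\le l.
\end{equation}
Set $\varphi=\jb x^{-2}$, $\Gamma=\varphi*W_{n+1}^2$, and $\theta=\eps^{1/k_0}$. Then $W_n^2\les\Gamma\les\eps^2$. We have
\[
e\mp J=\tfrac12\big(u^2+(u_t\pm u_x)^2\big)+O(W_0^3).
\]
Apply \eqref{interp} to $u$ and $u_t\pm u_x$, with $\chi$ a translate of $\varphi$, $l=m$, and $L^{2n+4}=1/\theta$. For $m$ so large that $L^{-2m}\le\delta$, we obtain
\begin{equation}\label{coer}
\varphi*(e\mp J)\ge c\,\theta\,\Gamma-C\delta.
\end{equation}
Apply \eqref{interp} also to $u_{m+1}$ and $v_m$, with $\chi=\Gamma$, $l=k_0$, and $L=1/\theta$. Since $\theta^{-2k_0}\Gamma\les1$, this gives
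\begin{equation}\label{lower}
\int\Gamma W_{s-1}^2\les\theta^2\int\Gamma W_s^2+\|W_m\|_{L^2}^2.
\end{equation}

Define
\[
q^\pm(t,x)=\int\Big(\int_{-\infty}^{\pm(x-x')}\varphi\Big)e(t,x')\,dx'.
\]
Then $|q^\pm|\les\eps^2$, $\dx q^\pm=\pm\varphi*e$, and $\dt q^\pm=\mp\varphi*J$. By \eqref{dens},
\begin{align*}
\frac d{dt}\int q^\pm\rho^\pm={}&\frac12\int(r_s^\pm)^2\,\varphi*(e\mp J)-\frac12\int u_s^2\,\varphi*(e\pm J)\\
&+O\Big(\int\eps\Gamma W_s^2+W_sW_m\Big).
\end{align*}
The second integral is $O(\int\Gamma W_{s-1}^2)$. Adding the two signs and using \eqref{coer}, \eqref{lower}, and $\eps\ll\theta\ll1$, we get
\[
\frac d{dt}\sum_\pm\int q^\pm\rho^\pm\ge c\,\theta\int\Gamma W_s^2-C\delta\|u\|_s^2-C\eps\|u\|_s.
\]

Now let $E=\sum_\pm\int(1-\eps^{-1}q^\pm)\rho^\pm$. For a suitable $C$, we have $E+C\eps^2\sim\|u\|_s^2+\eps^2$. Furthermore,
\[
\frac{dE}{dt}\le\Big(C-\frac{c\,\theta}\eps\Big)\int\Gamma W_s^2+\frac{C\delta}\eps\|u\|_s^2+C\|u\|_s.
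\]
The first term is non-positive and $\delta T\le\eps$. Gronwall's inequality proves Proposition~\ref{PROP:high}.

\section{The nearly resonant system}\label{SEC:5}

\subsection{Reduction of the problem}

With $\pi=\partial\LL/\partial u_t$, equation \eqref{KG} is generated by the Hamiltonian
\[
H=\int\tfrac12(\pi^2+u_x^2+u^2)+F(u,u_x,\pi)\,dx,
\]
where $F$ is smooth and at least cubic. Set $\zeta=2^{-1/2}(\omega(D)^{1/2}u+i\omega(D)^{-1/2}\pi)$. Then $i\dt\zeta=\nabla H(\zeta)$ with $\nabla=\partial/\partial\bar\zeta$. The quadratic part of $H$ is $H_2=\jb{\omega(D)\zeta,\zeta}$, and
\begin{equation}\label{norms}
2\|\zeta\|_{H^\sigma}^2=\|u\|_m^2+O(\eps^3).
\end{equation}

Let $V$ be the space of $z\in L^2$ with spectrum in $[-2\lambda,2\lambda]$, equipped with the $H^\sigma$-norm. Write $f^{+}=f$ and $f^{-}=\bar f$. Given signs $\iota\in\{\pm1\}^k$ and a symbol $a$ on $\R^k$, set
\[
T_a(f_1,\dots,f_k)(x)=\int a(\xi)\prod_{j=1}^k\big(\widehat f_j(\xi_j)e^{ix\xi_j}\big)^{\iota_j}d\xi,\qquad
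\Omega(\xi)=\sum_{j=1}^k\iota_j\omega(\xi_j).
\]
We abbreviate $T_a(z,\dots,z)$ to $T_a(z)$. We call $\int T_a(z)dx$ an \emph{admissible form} of degree $k$ if $a$ is smooth, is supported in $[-2\lambda,2\lambda]^k$, and satisfies $|\partial^\alpha a|\lea1$ for each $\alpha$. The exponent of $\lambda$ may depend on $\alpha$; only finitely many $\alpha$ will be used. The form depends only on the values of $a$ on the hyperplane $\sum\iota_j\xi_j=0$.

\begin{lemma}\label{LEM:NF}
There is $z\in C^1([0,T];V)$ with $\|z\|_V\le\eps$ and $\|z-\zeta\|_{H^\sigma}\lea\eps^2$ such that
\begin{equation}\label{zeq}
\big\|i\dt z-\omega(D)z-\nabla Z(z)\big\|_V\le\delta.
\end{equation}
Here $Z$ is a real-valued sum of admissible forms of degrees $3\le k\le K$, whose symbols are supported in $\{|\Omega|\le\lambda^{-2}\}$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. Define $H^\flat$ by replacing $F$ with its Taylor polynomial of degree $K$, and replacing $\zeta$ with $\chi(D/\lambda)\zeta$ in this polynomial. Then $H^\flat-H_2$ is a sum of admissible forms. The nonlinear part of $\nabla H$ loses one derivative. Proposition~\ref{PROP:high} and the tame product estimates therefore give
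\[
\|\nabla H(\zeta)-\nabla H^\flat(\zeta)\|_{H^\sigma}\les(\eps^{K-1}+\lambda^{1-k_0})\eps^{-M}\les\eps\delta.
\]
The projection $\zeta^\flat$ of $\zeta$ onto $V$ solves the equation generated by $H^\flat$ up to this error, and $\|\zeta-\zeta^\flat\|_{H^\sigma}\le\delta$.

On the hyperplane, each $\jb{\xi_i}$ is $\les\max_{j\ne i}\jb{\xi_j}$. By Young's inequality, the gradient of an admissible form of degree $k$ is thus a polynomial map on $V$ of size $\lea\|z\|_V^{k-1}$. The Poisson bracket of two admissible forms is a sum of admissible forms, because its symbols are products of symbols in which the contracted frequency is expressed through the others. The bracket with $H_2$ multiplies a symbol by $\pm i\Omega$.

We now treat the degrees $k=3,\dots,K$ in turn, as in \cite{BG}. Split each symbol $a$ of degree $k$ into $a\chi(2\lambda^2\Omega)$ and $a(1-\chi(2\lambda^2\Omega))$. The second part, divided by $\pm i\Omega$, defines an admissible form. Compose the Hamiltonian with the time-one map of the sum of these forms. By the Lie series, this removes the second parts, leaves the lower degrees unchanged, and changes the higher degrees by admissible forms.

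The composition $\Phi$ of these maps is symplectic and analytic on the ball of radius $\eps^{1/2}$ in $V$. It satisfies $\|\Phi^{\pm1}(z)-z\|_V\lea\|z\|_V^2$ and $\|d\Phi^{\pm1}\|\le2$. Moreover, $H^\flat\circ\Phi=H_2+Z+\mathcal R$ with $\|\nabla\mathcal R(z)\|_V\lea\|z\|_V^K$. Take $z=\Phi^{-1}(\zeta^\flat)$.
\end{proof}

\begin{lemma}\label{LEM:res}
Let $3\le k\le K$ and $\xi\in[-2\lambda,2\lambda]^k$, with $\sum\iota_j\xi_j=0$ and $|\Omega(\xi)|\le\lambda^{-2}$. Then $k\ge4$. If $k-1$ of the $\xi_j$ lie in an interval of length $d\le\lambda^{-2}$, then $\sum\iota_j=0$ and all the $\xi_j$ lie in an interval of length $kd$.
\end{lemma}

\begin{proof}
We have $(\omega(\xi_1)+\omega(\xi_2))^2-\omega(\xi_1+\xi_2)^2\ge3$. Hence $|\Omega|\gtrsim\lambda^{-1}$ when $k=3$.

Now suppose that $\xi_1,\dots,\xi_{k-1}$ lie in an interval of length $d$, and set $N=-\iota_k\sum_{j<k}\iota_j$. Then $|\xi_k-N\xi_1|\le(k-2)d$ and $\omega(\xi_k)=N\omega(\xi_1)+O(\lambda^{-2})$. Therefore $1=\omega(\xi_k)^2-\xi_k^2=N^2+O(\lambda^{-1})$. Since $\omega\ge1$, this forces $N=1$.
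\end{proof}

In particular, we may assume that $Z$ has no cubic part.

\subsection{Transversal interactions}

Set $d\mu_t=2\pi|\widehat z(t,\xi)|^2d\xi$ and $d\nu_t=\jb\xi^{2\sigma}d\mu_t$, so that $\nu_t(\R)\le\eps^2$. Let $\ell_0\sim\lambda^{-3}$ be a dyadic number. We say that a frequency $b$ is \emph{$\Lambda$-light at scale $\ell$}, at time $t$, if
\[
\nu_t([b-r,b+r])\le\Lambda r\qquad\text{for all }r\ge\ell.
\]
The parameter $\Lambda$ will always be comparable to $\eps^{3/2}$, so that $\eps^2\ll\Lambda\ell_0$.

Let $\beta=\eta/(2M+20)$ and $\kappa_r(x)=r(1+r|x|)^{-1-\beta}$. For $\delta^2\le r'\le r\le1$, we have
\begin{equation}\label{kernels}
\kappa_r*\kappa_{r'}\sim\kappa_{r'},\qquad \kappa_r\le(r/r')\kappa_{r'},\qquad\kappa_{r'}\le(r/r')^\beta\kappa_r\le\lambda\kappa_r.
\end{equation}
In particular, $\kappa_r*\kappa_{r'}\lea\kappa_{r'}$ whatever the order of $r$ and $r'$.

A \emph{piece of $z$ on an interval $B$} is a function $\jb{c_B}^\sigma\chi(D)z$, where $\chi$ is supported in $B$ and $|\chi^{(j)}|\les|B|^{-j}$. For each dyadic $\ell$, fix a smooth partition of unity $\{\chi_A\}$ indexed by the dyadic intervals $A$ of length $\ell$. We take $0\le\chi_A\le1$, supported in $2A$, with $|\chi_A^{(j)}|\les\ell^{-j}$. Set
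\[
n_A=\kappa_{\gamma\ell}*\big|\jb{c_A}^\sigma\chi_A(D)z\big|^2.
\]
A \emph{pair} $\A=(A,A')$ consists of two dyadic intervals of the same length $\ell_\A\le\ell_0$, with $c_A-c_{A'}\ge40\ell_\A$. If $\ell_\A<\ell_0$, we also require $c_A-c_{A'}\le400\ell_\A$. Its interaction is
\[
e_\A(t)=\int n_An_{A'}\,dx.
\]
Given a large constant $R$, we say that $\A$ is \emph{near} $b$ if $\ell_\A\ge\delta/R$ and, in addition, either $\ell_\A\ge\ell_0/R$ or $|c_A-b|\le R\ell_\A$. For a finite set $\Sigma$, we put
\[
\EE(\Sigma)=\sum_{b\in\Sigma}\ \sum_{\A\text{ near }b}\ell_\A e_\A.
\]

Let $y,y'$ be pieces on intervals $B,B'$ of length $\ell$, where $\delta\les\ell\les\ell_0$ and $d=\operatorname{dist}(B,B')\ge\ell$. Assume that either $\ell\sim\ell_0$, or both intervals are within $O(\ell)$ of one point of $\Sigma$. Then
\begin{equation}\label{dom}
\ell\int(\kappa_{\gamma\ell}*|y|^2)(\kappa_{\g\ell}*|y'|^2)\,dx\les\EE(\Sigma).
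\end{equation}
To see this, let $\ell'\sim\ell$ be the largest dyadic number not exceeding $\min(\ell_0,d/50)$, and decompose $y$ and $y'$ with the $\chi_A$ of length $\ell'$. The resulting $O(1)$ couples of intervals are pairs near $\Sigma$, so \eqref{kernels} gives \eqref{dom}. We fix $R$ large enough for the uses of \eqref{dom} below.

\subsection{The flux through a corner}

Given a base point $|\xi_*|\le3\lambda$, set $\varpi=\jb{\xi_*}^{2\sigma}$. For $|b-\xi_*|\le1$, we use two kinds of weights:
\[
\text{the \emph{ramp} }w=\varpi\,(\pm(\xi-b))_+,\qquad\text{the \emph{tent} }w=\varpi\,(3\ell-|\xi-b|)_+.
\]
In a ramp, $\pm$ is the sign of $\xi_*$, taken to be $+$ if $\xi_*=0$. In a tent, $\ell$ is dyadic and $\lambda\delta\le\ell\le\ell_0$. We denote the set of corners of $w$ by $\Sigma$.

For a tent, let $P_*$ be a smooth projection equal to $1$ on $\{|\xi-b|\le4\ell\}$ and supported in $\{|\xi-b|\le5\ell\}$. Put
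\[
y_*=\varpi^{1/2}P_*z,\qquad N=\kappa_{\gamma\ell}*|y_*|^2.
\]
Convolve $\kappa_1$ with a non-zero, non-negative, even Schwartz function with spectrum in $[-1,1]$, and rescale. This gives an even function $\phi\sim\kappa_{\gamma\ell}$ with spectrum in $[-\gamma\ell,\gamma\ell]$ and $|\phi'|\les\gamma\ell\,\phi$. Define $\Theta$ by $\Theta'=\phi*\phi$ and $\Theta(-\infty)=0$.

For a real weight $g$, we write $\rho_g=\operatorname{Re}(\bar z\,g(D)z)$. If $g$ is supported in the support of the tent and $\rho_g$ is tested against a translate of $\phi$ or $\Theta$, then $z$ may be replaced by $P_*z$. We do so without comment.

Let $\Theta_0=\Theta(\pm(\cdot-x_0))$ and $\WW=\frac12(\Theta_0w(D)+w(D)\Theta_0)$. The contribution of $\nabla Z$ to $\dt\int\Theta_0\rho_w$ is $dZ(z)[i\WW z]$.

\begin{lemma}\label{LEM:flux}
\textup{(i)} For a ramp, $\big|\dt\int w\,d\mu_t\big|\lea\gamma^{-2}\EE(\Sigma)+\delta$.

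\textup{(ii)} For a tent whose corners are $\Lambda$-light at scale $\delta$,
\[
\big|dZ(z)[i\WW z]\big|\lea\gamma^{-2}\EE(\Sigma)+\delta+\Lambda\ell^2N(x_0).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Decomposition.} Fix one form in $Z$, with symbol $a$ and signs $\iota$. On $\R^k$, set
\[
d(\xi)=\min_{b'\in\Sigma}\max_j|\xi_j-b'|,\qquad l(\xi)=\min\Big(\ell_0,\max\Big(\delta,\frac{d(\xi)}{1000K}\Big)\Big).
\]
Take a Whitney partition of unity subordinate to cubes $Q=Q_1\times\dots\times Q_k$ of side $\ell_Q$, with $\ell_Q\le l\le10\ell_Q$ on $Q$. Write $a=\sum a_Q$ accordingly. We discard the cubes which contain no point as in Lemma~\ref{LEM:res}, since their forms vanish. The number of remaining cubes is $\lea1$, so it suffices to estimate each of them. We have
\begin{equation}\label{kerrep}
T_{a_Q}(f_1,\dots,f_k)(x)=\int\check a_Q(h)\prod_jf_j^{\iota_j}(x-h_j)\,dh,\qquad|\check a_Q(h)|\lea\prod_j\frac{\ell_Q}{\jb{\ell_Qh_j}^4}.
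\end{equation}
We may insert in the $j$th slot a smooth projection $P_j$, equal to $1$ on $2Q_j$ and supported in $3Q_j$. Set $y_j=\jb{c_{Q_j}}^\sigma P_jz$.

Call $Q$ \emph{fine} if $l<\ell_0$ somewhere on $Q$. All the $Q_j$ are then within $O(\ell_Q)$ of one corner, and $\sum\iota_j=0$ by Lemma~\ref{LEM:res}. If $Q$ is not fine, then $\ell_Q\sim\ell_0$.

Call $Q$ \emph{terminal} if $l=\delta$ somewhere on $Q$. A non-terminal cube is \emph{transversal} if there are four distinct indices with
\[
\operatorname{dist}(Q_{j_1},Q_{j_2})\ge10\ell_Q,\qquad\operatorname{dist}(Q_{j_3},Q_{j_4})\ge10\ell_Q.
\]
Otherwise it is \emph{narrow}.

In a narrow cube, order the coordinates of a point as in Lemma~\ref{LEM:res} increasingly. One of $\xi_{k-1}-\xi_1$ and $\xi_k-\xi_2$ is at most $12\ell_Q$. By that lemma, $\sum\iota_j=0$ and all the $Q_j$ lie in an interval of length $14K\ell_Q$. This interval contains no corner, by the definition of $l$.

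\smallskip
\emph{Step 2: The main terms.} Let $\widetilde a_Q=a_Q\sum_j\iota_jw(\xi_j)$. If $Q$ is narrow, then $w$ is affine on the interval above, with some slope $|w'|\le\varpi$. Hence
\begin{equation}\label{narrow}
T_{\widetilde a_Q}(z)=-iw'\,\dx T_{a_Q}(z).
\end{equation}
If $Q$ is terminal or transversal, we claim that
\begin{equation}\label{main}
\|T_{\widetilde a_Q}(z)\|_{L^1}\lea\ell_Q\int\prod_j\big(\kappa_{\ell_Q}*|y_j|\big)dx\lea\gamma^{-2}\EE(\Sigma)+\delta.
\end{equation}

We may assume that some $Q_j$ meets the support of $w$, so that $\jb{c_{Q_j}}\gtrsim\jb{\xi_*}$. Since $Q$ meets the hyperplane, the same holds for a second index. Thus $\varpi\les\prod_j\jb{c_{Q_j}}^\sigma$.

If $Q$ is fine, we may subtract from $w$ its value at the nearby corner, because $\sum\iota_j=0$. The resulting piecewise affine function is $O(\varpi\ell_Q)$ on each $3Q_j$. After a smooth localization to $2Q_j$, its kernel is $O(\varpi\ell_Q\kappa_{\ell_Q})$. If $Q$ is not fine, the same kernel bound holds for $w$ itself, up to a power of $\lambda$. This proves the first inequality in \eqref{main}.

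For the second, note that $\|y_j\|_{L^2}+\|y_j\|_{L^\infty}\les\eps$. This settles the terminal cubes. For a transversal cube, use
\[
(\kappa_{\ell_Q}*|y_j|)^2\les\gamma^{-1}\kappa_{\gamma\ell_Q}*|y_j|^2
\]
on the four distinguished factors. Then apply the Cauchy--Schwarz inequality and \eqref{dom} to the two separated couples.

The contribution of $Q$ to $\dt\int w\,d\mu_t$ is $i\int T_{\widetilde a_Q}(z)dx$. The linear flow contributes nothing, and the error in \eqref{zeq} contributes $\lea\delta$. Hence (i) follows from \eqref{narrow} and \eqref{main}.

\smallskip
\emph{Step 3: Proof of \textup{(ii)}.} The contribution of $Q$ is
\[
i\sum_j\iota_j\int T_{a_Q}(z,\dots,\WW z,\dots,z)\,dx,
\]
with $\WW z$ in the $j$th slot. It vanishes unless some $Q_j$ meets $\{|\xi-b|\le(3+\gamma)\ell\}$.

Suppose first that some $Q_i$ is not contained in $\{|\xi-b|\le4\ell\}$. Then $Q$ is not terminal and $\ell_Q\gtrsim\ell$. It is not narrow either. Indeed, a narrow cube which contributes has $1000K\ell_Q\le2\ell+14K\ell_Q$, so that $14K\ell_Q\le\ell/2$. Thus $Q$ is transversal. The operator $\WW$ shifts frequencies by at most $\gamma\ell\ll\ell_Q$, so we may replace $\WW z$ by $\WW P_jz$. By \eqref{kernels},
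\[
|\WW P_jz|\les\varpi\ell\,\kappa_\ell*|P_jz|\lea\varpi\ell_Q\,\kappa_{\ell_Q}*|P_jz|.
\]
We conclude as in \eqref{main}.

Suppose now that every $Q_i$ lies in $\{|\xi-b|\le4\ell\}$. Then $Q$ is fine and $\ell_Q\les\ell$. Lightness of the corners and Bernstein's inequality give
\begin{equation}\label{sup}
\|y_i\|_{L^\infty}\les\Lambda^{1/2}\ell_Q,\qquad\|y_*\|_{L^\infty}\les\Lambda^{1/2}\ell.
\end{equation}
In \eqref{kerrep}, write
\[
\WW z(x-h_j)=\Theta_0(x)\,w(D)z(x-h_j)+r(x,h_j),
\]
where
\[
r(x,h)=\big(\Theta_0(x-h)-\Theta_0(x)\big)w(D)z(x-h)+\tfrac12[w(D),\Theta_0]z(x-h).
\]
The first part contributes $i\int\Theta_0T_{\widetilde a_Q}(z)dx$. If $Q$ is terminal or transversal, we use \eqref{main}. If $Q$ is narrow, we integrate by parts using \eqref{narrow}. We bound two factors by \eqref{sup}, two by $\kappa_{\ell_Q}*|y_*|$, and any others by $1$. Since $|\Theta_0'|\sim\kappa_{\gamma\ell}(\cdot-x_0)$, the result is $\lea\Lambda\ell_Q^2N(x_0)$.

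It remains to estimate $r$. We use
\[
|\Theta_0(x)-\Theta_0(x-h)|\le\int_{|h'|\le|h|}|\Theta_0'(x-h')|\,dh'.
\]
The kernel of $w(D)$ is $O(\varpi\min(\ell^2,h^{-2}))$, and $\ell(1+\ell|h|)^{-1}\les\lambda\kappa_\ell(h)+\delta$. Together with \eqref{kernels} and \eqref{sup}, this gives
\[
|[w(D),\Theta_0]z|\lea\varpi^{1/2}\Lambda^{1/2}\ell\,(|\Theta_0'|+\delta),\qquad\|w(D)z\|_{L^\infty}\les\varpi^{1/2}\Lambda^{1/2}\ell^2.
\]
Consequently,
\[
\int\frac{\ell_Q}{\jb{\ell_Qh}^4}|r(x,h)|\,dh\lea\varpi^{1/2}\Lambda^{1/2}\frac{\ell^2}{\ell_Q}\big(|\Theta_0'(x)|+\delta\big).
\]
There are at least three other factors. We bound one by $\Lambda^{1/2}\ell_Q$, two by $\kappa_{\ell_Q}*|y_*|$, and any others by $1$. Each carries a factor $\varpi^{-1/2}$, which absorbs the weight. The total is $\lea\Lambda\ell^2N(x_0)+\delta$.
\end{proof}

\subsection{The interaction functional}

Let $w,\widetilde w$ be tents with the same $\ell$ and centers $b,\widetilde b$. Assume that $b-\widetilde b\ge40\ell$, and that $b-\widetilde b\le400\ell$ if $\ell<\ell_0$. Let $\Sigma$ be the set of their six corners, and define
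\[
\II=\iint\Theta(x-x')\rho_w(x)\rho_{\widetilde w}(x')\,dx\,dx'.
\]

\begin{lemma}\label{LEM:mor}
If the six corners are $\Lambda$-light at scale $\delta$, then
\[
\dt\II\ge c\lambda^{-3}\ell^3\,\mathsf e-C\lambda^C\ell^2\big(\gamma\EE(\Sigma)+\Lambda\delta\big).
\]
Here we may always take $\mathsf e=0$. We may also take $\mathsf e=e_\A$ for any pair of length $\ell$ with $|c_A-b|\le\ell$ and $|c_{A'}-\widetilde b|\le\ell$.
\end{lemma}

\begin{proof}
Let $N,\widetilde N$ be associated with the two tents. By \eqref{dom}, $\ell\int N\widetilde N\les\EE(\Sigma)$. With the projections inserted, we have
\[
\|\rho_{\widetilde w}\|_{L^1}\les\Lambda\ell^2,\qquad\int N|\rho_{\widetilde w}|\les\ell\int N\widetilde N,
\]
and symmetrically for $w$. By Lemma~\ref{LEM:flux}\,(ii), the contribution of $\nabla Z$ is therefore $\lea\Lambda\ell^2(\gamma^{-2}\EE(\Sigma)+\delta)$. This is acceptable because $\Lambda\gamma^{-2}\le\gamma$. The error in \eqref{zeq} contributes $O(\ell^2\eps^3\delta)$.

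Under the linear flow, $\dt\rho_w+\dx J_w=0$, where
\[
J_w=\operatorname{Re}\iint w(\xi)\frac{\omega(\xi)-\omega(\xi')}{\xi-\xi'}\,\widehat z(\xi)\overline{\widehat z(\xi')}e^{ix(\xi-\xi')}d\xi\,d\xi'.
\]
The quotient equals $\omega'(\xi)$ plus $\xi-\xi'$ times a smooth function with bounded derivatives. Since $|\phi'|\les\gamma\ell\phi$, it follows that
\[
\phi*J_w=\phi*\rho_{\omega'w}+O(\gamma\ell^2N).
\]
Set $v=\omega'((b+\widetilde b)/2)$, $g=(\omega'-v)w$, and $\widetilde g=(v-\omega')\widetilde w$. We have $|\phi*\rho_w|\les\ell N$. Up to $O(\gamma\ell^3\int N\widetilde N)$, the contribution of the linear flow is thus
\begin{equation}\label{linear}
\int(\phi*\rho_g)(\phi*\rho_{\widetilde w})+(\phi*\rho_w)(\phi*\rho_{\widetilde g})\,dx.
\end{equation}
Since $\omega''=\jb\xi^{-3}$ and $b-\widetilde b\lea\ell$, we have
\[
\lambda^{-3}\ell\,w\les g\lea\ell\,w,\qquad\|g''\|_{TV}\lea\varpi\ell,\qquad|\phi*\rho_g|\lea\ell^2N,
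\]
where $\|\cdot\|_{TV}$ is the total mass of a measure. The same bounds hold for $\widetilde g$.

We next prove a G\r{a}rding inequality. Fix $x_0$, and let $q=\phi(\cdot-x_0)^{1/2}$ and $f=P_*z$. For $h\in\{w,g\}$, let $\check h$ be the kernel of $h(D)$. Then
\[
\phi*\rho_h(x_0)=\jb{h(D)(qf),qf}+\frac12\iint\check h(x-x')(q(x)-q(x'))^2f(x')\overline{f(x)}\,dx\,dx'.
\]
We have $|\check h(x)|\les\|h''\|_{TV}\,x^{-2}$ and
\[
\int\frac{(q(x)-q(x'))^2}{(x-x')^2}\,dx'\les\gamma\ell\,q(x)^2.
\]
For the latter, use $|q'|\les\gamma\ell q$ when $|x-x'|\le(\gamma\ell)^{-1}$, and \eqref{kernels} otherwise. The double integral is therefore $O(\gamma\ell\|h''\|_{TV}\|qf\|_{L^2}^2)$. The first term is non-negative.

If $|c_A-b|\le\ell$, then $w\ge\varpi\ell\chi_A^2$. Moreover, the rapid decay of the kernel of $\chi_A(D)$ gives $\|[\chi_A(D),q]f\|_{L^2}\les\gamma\|qf\|_{L^2}$. Hence
\[
\phi*\rho_w\ge c\ell\,n_A-C\gamma\ell N,\qquad\phi*\rho_g\ge c\lambda^{-3}\ell^2n_A-C\lambda^C\gamma\ell^2N.
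\]
Without a condition on $A$, the same bounds hold with $n_A$ replaced by $0$. Insert these bounds, and their analogues for $\widetilde w$ and $\widetilde g$, in \eqref{linear}. Together with the upper bounds above, they give $c\lambda^{-3}\ell^3\mathsf e-C\lambda^C\gamma\ell^3\int N\widetilde N$, as required.
\end{proof}

\section{Proof of Proposition \ref{PROP:low}: A maximum principle in frequency}\label{SEC:6}

We say that a pair $\A$ is $\Lambda$-light if $c_A$ and $c_{A'}$ are $\Lambda$-light at scale $\ell_\A$. Set
\[
Y_t(\Lambda)=\sum_{\A\ \Lambda\text{-light at time }t}\ell_\A^2\,e_\A(t),\qquad X(\Lambda)=\int_0^TY_t(\Lambda)\,dt.
\]
We have $\sum_{\ell_\A=\ell}e_\A\les\ell\eps^4$. Hence $X(\Lambda)\le T$, and the pairs with $\ell_\A<\lambda\delta$ contribute $\lea\delta$ to $Y_t$. The main step is the following estimate.

\begin{proposition}\label{PROP:X}
For $\Lambda\sim\eps^{3/2}$, we have $X(\Lambda)\lea\eps^3$.
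\end{proposition}

\subsection{Touching by parabolas}

Fix a pair $\A=(A,A')$ of length $\ell\ge\lambda\delta$ with $|c_A|,|c_{A'}|\le3\lambda$. For $|\tau|\le10\ell_0$, consider the tents with centers $c_A+\tau$ and $c_{A'}+\tau$, and with base points $c_A$ and $c_{A'}$. Let $\Sigma_\tau$ be their set of corners, and let $\II(t,\tau)$ be their interaction functional.

At each of the six corners, place a ramp with the same base point as the corresponding tent. Let $U(t,\tau)$ be the integral of the sum of these ramps against $\mu_t$. Then $U$ is convex in $\tau$ and $|\partial_\tau U|\les\eps^2$. Moreover, $\partial_\tau^2U$ is comparable to the sum of the densities of $\nu_t$ at the points of $\Sigma_\tau$.

Let $\psi$ be smooth, with $|\psi|\le2$ and $\psi(x)=x$ for $|x|\le1$. For a large constant $K_0$ and $|p|\le2\ell_0$, define
\begin{align*}
\GG^\pm(t,\tau)&=U(t,\tau)\pm\Lambda\ell^2\,\psi\Big(\frac{\II(t,\tau)}{\lambda\Lambda^2\ell^4}\Big),\\
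\FF^\pm(t,p)&=\max_{|\tau|\le10\ell_0}\big(\GG^\pm(t,\tau)-K_0\Lambda(\tau-p)^2\big).
\end{align*}
Let $\tau^\pm(p)$ be the smallest maximizer at time $t$. It is non-decreasing in $p$.

\begin{lemma}\label{LEM:touch}
There are constants $K_0$ and $K_1$, independent of $\eps$, such that the following statements hold at each time.

\textup{(i)} Let $\tau_0\in\ell\mathbb Z$ with $|\tau_0|\le\ell_0$. If the translated pair $\A+\tau_0$ is $\Lambda$-light, then $|\tau^+(p)-\tau_0|\le\ell/3$ for all $p$ in some interval of length $\ell/2$.

\textup{(ii)} At $\tau=\tau^\pm(p)$, the six corners are $K_1\Lambda$-light at scale $\delta$, and the argument of $\psi$ lies in $(-1,1)$.

\textup{(iii)} We have $\int_{-2\ell_0}^{2\ell_0}\EE(\Sigma_{\tau^\pm(p)})\,dp\les Y_t(K_1\Lambda)$.
\end{lemma}

\begin{proof}
(i) By lightness, $\GG^+$ differs from the tangent line of $U$ at $\tau_0$ by at most $C\Lambda(\ell^2+(\tau-\tau_0)^2)$, where $C$ is independent of $K_0$. Let $\alpha=O(\eps^2)$ be the slope of this line, and set $p_0=\tau_0-\alpha/(2K_0\Lambda)$. Up to an additive constant, the function to be maximized is
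\[
-K_0\Lambda\big(\tau-\tau_0-(p-p_0)\big)^2+O\big(\Lambda(\ell^2+(\tau-\tau_0)^2)\big).
\]
For $K_0$ large and $|p-p_0|\le\ell/4$, its maximizers lie within $\ell/3$ of $\tau_0$. These values of $p$ belong to $[-2\ell_0,2\ell_0]$ because $\eps^2\ll\Lambda\ell_0$. We now fix $K_0\ge100$.

(ii) Write $\GG=\GG^\pm$ and $\tau=\tau^\pm(p)$. Comparison with the value at $p$ gives
\[
K_0\Lambda(\tau-p)^2\le C\eps^2|\tau-p|+4\Lambda\ell^2,
\]
so that $|\tau|\le3\ell_0$. For $0<d\le2\ell_0$, maximality gives
\begin{equation}\label{second}
\GG(\tau+d)+\GG(\tau-d)-2\GG(\tau)\le2K_0\Lambda d^2.
\end{equation}
The corresponding second difference of $U$ is
\[
\gtrsim d\sum_{b\in\Sigma_\tau}\nu_t([b-d/2,b+d/2]).
\]
Since $|\GG-U|\le2\Lambda\ell^2$, the corners are $C\Lambda$-light at scale $\ell$. Radii larger than $\ell_0$ are covered by the bound on the total mass. It follows that $|\II|\les\Lambda^2\ell^4$ within distance $3\ell$ of $\tau$. In that range, the argument of $\psi$ lies in $(-1,1)$, and
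\[
\GG=U\pm\frac{\II}{\lambda\Lambda\ell^2}.
\]

Let $\MM$ be the least number $\ge\Lambda$ such that the six corners are $\MM$-light at scale $\delta$. It is finite. Let $\delta\le d\le\ell$, and let $\Delta^2$ be any second difference in $\tau$ which involves only points within $3d$ of $\tau$. We claim that
\begin{equation}\label{Idiff}
|\Delta^2\II|\les\log(1/\delta)\,d^2\ell^2\Lambda\MM.
\end{equation}

The first differences of a tent are $O(\varpi d)$. The terms with one difference on each tent are therefore $O((d\,\ell\Lambda)^2)$.

In the other terms, one tent is replaced by a function $g=O(\varpi d)$ supported within $O(d)$ of its corners. The density of the other tent has $L^1$-norm $O(\Lambda\ell^2)$. So it suffices to show that
\[
|\jb{g(D)z,\Theta_0z}|\les\log(1/\delta)\,d^2\MM.
\]
We treat one corner at a time, and we may assume that $\varpi=1$. We have $\|g(D)z\|_{L^2}\les d\,(d\MM)^{1/2}$. The part of $z$ with frequencies within $Cd$ of the corner has norm $\les(d\MM)^{1/2}$, and $\Theta_0$ is bounded.

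Let $z_r$ be the part of $z$ with frequencies at distance $\sim r$ from the corner, where $Cd\le r\les\ell$. Since $|\widehat{\Theta_0}(\xi)|\les1/|\xi|$ away from the origin, on the support of $g$ we have
\[
|\widehat{\Theta_0z_r}|\les r^{-1}\|\widehat{z_r}\|_{L^1}\les\MM^{1/2}.
\]
Hence each of the $O(\log(1/\delta))$ dyadic values of $r$ contributes $O(d^2\MM)$. This proves \eqref{Idiff}.

Combining \eqref{second} and \eqref{Idiff}, we obtain $\MM\les\Lambda+\lambda^{-1}\log(1/\delta)\MM$. Thus $\MM\les\Lambda$, which proves (ii).

(iii) Let $p_1<p_2$ and $\tau_j=\tau^\pm(p_j)$. Suppose that $\tau_2-\tau_1\le d$, where $\delta\le d\le\ell_0$. Maximality at $\tau_1$ and $\tau_2$ gives
\[
\big[\GG(\tau_2+d)-\GG(\tau_2)\big]-\big[\GG(\tau_1)-\GG(\tau_1-d)\big]\le K_0\Lambda\big(4d^2-2d(p_2-p_1)\big).
\]
The left-hand side is at least $-C\Lambda d^2$. This follows from the convexity of $U$, together with \eqref{Idiff} if $d\le\ell$ and with $|\GG-U|\le2\Lambda\ell^2$ if $d>\ell$. Hence $p_2-p_1\les d$.

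Consequently, a given pair $\mathbf B$ is near a point of $\Sigma_{\tau^\pm(p)}$ only for a set of $p$ of measure $O(\ell_{\mathbf B})$. If this set is non-empty, then $\mathbf B$ is $C\Lambda$-light, by (ii) or by the bound on the total mass. Summing over $\mathbf B$ and increasing $K_1$, we obtain (iii).
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Proposition \ref{PROP:X}]
The functions $\GG^\pm$ are $C^1$ in $t$, uniformly in $\tau$. Hence $\FF^\pm$ is Lipschitz in $t$, and
\[
\dt\FF^\pm(t,p)=(\dt\GG^\pm)(t,\tau^\pm(p))\qquad\text{for almost every }t.
\]
By Lemma~\ref{LEM:touch}\,(ii), we may apply Lemmas~\ref{LEM:flux}\,(i) and~\ref{LEM:mor} at the maximizers. Since $\gamma^{-2}\le\gamma/\Lambda$, they give
\[
\pm\dt\FF^\pm\ge c\,\frac{\ell}{\lambda^4\Lambda}\,\mathsf e-C\lambda^C\Big(\frac\gamma\Lambda\,\EE(\Sigma_{\tau^\pm(p)})+\delta\Big).
\]
For $\FF^-$, we take $\mathsf e=0$. For $\FF^+$, we take $\mathsf e=e_{\A+\tau_0}$ on the intervals of $p$ given by Lemma~\ref{LEM:touch}\,(i), and $\mathsf e=0$ elsewhere. These intervals are disjoint for different $\tau_0$.

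We add the two inequalities and integrate in $p$ and $t$. Using Lemma~\ref{LEM:touch}\,(iii) and $|\FF^+-\FF^-|\le4\Lambda\ell^2$, we obtain
\[
\int_0^T\sum_{\substack{\tau_0\in\ell\mathbb Z,\ |\tau_0|\le\ell_0\\ \A+\tau_0\ \Lambda\text{-light}}}\ell^2e_{\A+\tau_0}\,dt\lea\Lambda^2+\gamma X(K_1\Lambda)+\delta T.
\]
The pairs of length at least $\lambda\delta$ with non-zero interaction are covered by $\lea1$ such families of translates. Since $\delta T\le\eps^{10}$, we conclude that
\[
X(\Lambda)\le C\lambda^C\eps^3+\eps^{1/5}X(K_1\Lambda).
\]
We iterate this inequality $5(M+3)$ times. The parameter stays comparable to $\eps^{3/2}$, and the exponent of $\lambda$ does not change. The bound $X\le T\le\eps^{-M}$ then finishes the proof.
\end{proof}

\subsection{Almost conservation of the Sobolev norm}

\begin{proof}[Proof of Proposition \ref{PROP:low}]
Take $\Lambda=\eps^{3/2}$ and a base point $\xi_*\in\ell_0\mathbb Z$ with $|\xi_*|\le3\lambda$. Let $U(t,\tau)$ now denote the integral against $\mu_t$ of the single ramp with corner $\xi_*+\tau$. Set
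\[
\FF(t,p)=\max_{|\tau|\le10\ell_0}\big(U(t,\tau)-K_0\Lambda(\tau-p)^2\big).
\]
The proofs of Lemma~\ref{LEM:touch}\,(ii) and (iii) apply, with the correction term absent. Hence Lemma~\ref{LEM:flux}\,(i) and Proposition~\ref{PROP:X} give
\[
\int_0^T\int_0^{\ell_0}|\dt\FF|\,dp\,dt\lea\gamma^{-2}X(K_1\Lambda)+\delta T\lea\eps^{5/2}.
\]
Since $|\partial_\tau U|\les\eps^2$, we also have $|\FF(t,p)-U(t,p)|\les\eps^4/\Lambda=\eps^{5/2}$. Therefore
\begin{equation}\label{final}
\int_0^{\ell_0}|U(t,p)-U(0,p)|\,dp\lea\eps^{5/2}.
\end{equation}

The function $g(\xi)=\jb\xi^{2\sigma}-\jb\xi$ satisfies $g(0)=g'(0)=0$ and $|g''(b)|\les\jb b^{2\sigma}$. By Taylor's formula,
\[
g(\xi)=\int_0^\infty g''(b)(\xi-b)_+\,db+\int_{-\infty}^0g''(b)(b-\xi)_+\,db.
\]
Only $|b|\le2\lambda$ matters on the support of $\mu_t$. Summing \eqref{final} over the $\lea1$ base points shows that $\int g\,d\mu_t$ changes by $\lea\eps^{5/2}$.

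Finally, $\int\jb\xi\,d\mu_t=H_2(z)$ differs from the conserved energy $H$ by $\lea\eps^3$. Thus $\|z\|_{H^\sigma}^2$ changes by $\lea\eps^{5/2}$. Lemma~\ref{LEM:NF} and \eqref{norms} transfer this bound to $\|u\|_m^2$. This proves Proposition~\ref{PROP:low}, and with it Theorem~\ref{THM}.
\end{proof}

\end{document}
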